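\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\al{\alpha}
\newcommand\la{\lambda}
\newcommand\ka{\kappa}
\newcommand\ve{\varepsilon}
\newcommand\vD{\varDelta}
\newcommand\vL{\varLambda}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\NN{\mathbb N}
\newcommand\FF{\mathbb F}
\newcommand\CH{\mathcal H}
\newcommand\CK{\mathcal K}
\newcommand\CL{\mathcal L}
\newcommand\CS{\mathcal S}
\newcommand\CX{\mathcal X}
\newcommand\FM{\mathfrak M}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\ol{\overline}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Res{\operatorname{Res}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand\para[1]{\par\medskip\textbf{#1}\addtocounter{thm}{1}\ }
\newcommand\rem[1]{\par\medskip\noindent\textbf{Remark #1}\addtocounter{thm}{1}\ }

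\begin{document}
\title[Quiver varieties twisted by Frobenius]
{Quiver varieties twisted by Frobenius, and the Weyl modules
of quantum groups and $v$-Schur algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ be a power of a prime $p$. For any graph without loops, we
replace the linear maps in the definition of Nakajima's quiver variety
by Frobenius-semilinear maps. We prove that the irreducible components of
the nilpotent part of this space form a basis of the Weyl module of the
quantum group at $q=v$, over $\ZZ[1/p]$, and that their intersection form
is the contravariant form up to an explicit unit. Thus the simple
characters and the Jantzen filtrations at roots of unity can be read off
from intersection numbers. In types $ADE$, the convolution algebra of
top-dimensional cycles is the generalized $v$-Schur algebra. We also
obtain a quantum analogue of Lusztig's semicanonical basis for every
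symmetric Kac--Moody algebra.
\end{abstract}
\maketitle

\addtocounter{section}{-1}
\section{Introduction}
Let $\Gamma$ be a finite graph without loops, and let $U_q$ be the quantum
group of the associated symmetric Kac--Moody algebra. For a dominant
weight $\la$, the integral form of $U_q$ has a Weyl module $\vD(\la)$,
with a contravariant form $(\ ,\ )$. Over a field, the ranks of this form
give the character of the simple module. Over a discrete valuation ring,
the form defines the Jantzen filtration. Two cases occur in the work of
Shoji and Wada [SW]. If $\Gamma$ is of type $A$, the $\vD(\la)$ are the
Weyl modules of the $v$-Schur algebras, to which their product formula
reduces a part of the decomposition matrix of the cyclotomic $v$-Schur
algebra. If $\Gamma$ is a cycle, $\vD(\la)$ is the submodule of a higher
level Fock space generated by the vacuum.

In characteristic zero, the decomposition numbers of cyclotomic $v$-Schur
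algebras are now known to be values of affine Kazhdan--Lusztig polynomials
([RSVV], [Lo]). The varieties behind these polynomials depend on the order
of the parameter. For $q=1$ there is a more direct geometry, in which the
Weyl module itself is visible. By Ginzburg [Gi] and Nakajima [N1], [N2],
it is the top homology of a Lagrangian subvariety of a quiver variety, and
its form is the intersection form. The irreducible components also
parametrize Lusztig's semicanonical basis [L3]. For the related
description of modules over the classical Schur algebra by perverse
sheaves, see [M].

It is natural to ask for a construction of this kind with $q\ne1$.
The known geometric constructions of $U_q$ leave the setting of algebraic
cycles. They use functions on finite sets ([R], [BLM]), Grothendieck
groups of sheaves [L1], equivariant $K$-theory ([N3], [CK]), or twisted
sheaves [Ga].

In this paper we give such a construction when $q$ is a prime power $v$.
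We work in characteristic $p$, and require every map $f$ in a
representation of the framed double quiver to satisfy $f(\xi u)=\xi^vf(u)$.
For each dimension vector $\nu$ we obtain a smooth space $\FM(\nu)$ of the
usual dimension $2d(\nu)$, a complete subspace $L(\nu)$ of dimension
$d(\nu)$, and an analogue $Z$ of the Steinberg variety. Put $R=\ZZ[1/p]$,
and write $A_{\rm top}$ for the free $R$-module on the irreducible
components. Our main result (Theorem 3.2) is an isomorphism of modules
over the quantum group at $q=v$,
\begin{equation*}\tag{*}
\bigoplus_\nu A_{\rm top}(L(\nu))\simeq\vD_R(\la),\qquad
(x,y)=(-1)^{d(\nu)}v^{|\nu|}\langle x,y\rangle ,
\end{equation*}
where $\langle\ ,\ \rangle$ is the intersection form. If $\Gamma$ is of
finite type, we also have an isomorphism of the convolution algebra with
the generalized $v$-Schur algebra,
\begin{equation*}\tag{**}
A_{\rm top}(Z)\simeq\CS_R(\la).
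\end{equation*}
In the simplest case, the cotangent bundle of $\mathbb P^{n-1}$, whose
Euler number is $\pm n$, is replaced by a bundle whose Euler number is
$\pm(1+v^2+\cdots+v^{2n-2})$ up to a power of $v$.

Modulo a prime $\ell\ne p$, the number $v$ becomes a root of unity. So
one intersection matrix governs the simple modules and the Jantzen
filtrations for all $\ell$ at once (Corollary 3.3). Moreover, the bases in
(*) for all $\la$ come from a single basis of the negative part of the
quantum group (Theorem 3.11). In type $A$, (**) gives a Springer theory
for the $v$-Schur algebra and the Hecke algebra.

The plan of the proof is that of [N2]. The induction on components is due
to Lusztig and to Kashiwara--Saito [KS], and the description of points as
subspaces follows [L2]. Smoothness comes from the vanishing of the
differential of Frobenius, as for Drinfeld's shtukas. In type $A$, Elias
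[E] found an algebraic $q$-deformation of the Satake equivalence. We
recall that Z.~Yun and X.~Zhu have proposed a Frobenius-twisted affine
Grassmannian of $GL_n$ as its geometric source. We have not seen a written
account, and we claim no priority for the idea of a Frobenius twist in
type $A$.

Section 1 collects what we need on Weyl modules. In Section 2 we construct
the spaces. In Section 3 we prove the main results, assuming three
relations among Hecke correspondences. These relations are proved in
Section 4.

\section{Weyl modules and generalized $v$-Schur algebras}
\para{1.1.}
Let $I$ be the set of vertices of $\Gamma$. Multiple edges are allowed.
We fix a weight lattice $X$ for which the simple roots $\al_i$, and also
the simple coroots $\al_i^\vee$, are linearly independent. Put
$(\al_i,\al_i)=2$, and let $-(\al_i,\al_j)$ be the number of edges joining
$i\ne j$. For a weight $\mu$, put $\mu_i=\langle\al_i^\vee,\mu\rangle$.
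Dimension vectors are written as $\nu=\sum\nu_i\al_i\in\NN[I]$, and
$|\nu|=\sum\nu_i$. For a dominant weight $\la$, put
$d(\nu)=\sum\la_i\nu_i-(\nu,\nu)/2$. If $\mu=\la-\nu$, then
\begin{equation*}\tag{1.1.1}
d(\nu+n\al_i)-d(\nu)=n(\mu_i-n)\qquad(n\in\ZZ).
\end{equation*}

Let $K$ be a commutative $\ZZ[q,q^{-1}]$-algebra. We denote by $\dot U_K$
the modified quantum group with divided powers over $K$, by $1_\mu$ its
idempotents, and by $U^-_K$ the negative part of the quantum group
[L1, Ch.~23, 31]. By [L1, 14.3.2, 14.4.11], the Weyl module is
\begin{equation*}\tag{1.1.2}
\vD_K(\la)=U^-_K\Big/\sum_{i\in I}\sum_{n>\la_i}U_K^-F_i^{(n)},
\end{equation*}
and it is free on its canonical basis. Let $\eta$ be the image of $1$.
The contravariant form is the unique symmetric form such that
$(\eta,\eta)=1$, distinct weight spaces are orthogonal, and $E_i^{(n)}$ is
adjoint to $F_i^{(n)}$. If $K$ is a field, the quotient $L_K(\la)$ by the
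radical is absolutely simple.

Throughout, $v>1$ is a power of a prime $p$. We regard $R=\ZZ[1/p]$, $\QQ$
and $\FF_\ell$ ($\ell\ne p$) as $\ZZ[q,q^{-1}]$-algebras by $q\mapsto v$,
and put $[n]=(v^n-v^{-n})/(v-v^{-1})$. The $j$-th term of the Jantzen
filtration of $\vD_{\FF_\ell}(\la)$ is the image of
$\{x\in\vD_R(\la)\mid(x,\vD_R(\la))\subset\ell^jR\}$.

The next two lemmas are standard for generic $q$; the second is a form of
the Gabber--Kac theorem. We include proofs for $q=v$.

\begin{lem}
$\vD_\QQ(\la)$ is absolutely simple.
\end{lem}
\begin{proof}
Let $D(q)$ be the determinant of the form on the canonical basis of the
weight space $\la-\nu$. On this space our form is $q^{d(\nu)}$ times that
of [L1, 19.1.2]. Hence the highest coefficient of $D(q)$ is $1$, by almost
orthonormality [L1, 19.3.3]. The form commutes with the bar involution, so
$D(q)=D(q^{-1})$. Thus $D$ has no rational root other than possibly
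$\pm1$, and $D(v)\ne0$.
\end{proof}

\begin{lem}
Let $M$ be an $X$-graded $\QQ$-vector space with locally nilpotent
operators $E_i,F_i$ of degrees $\al_i,-\al_i$. Assume that
$E_iF_j-F_jE_i=\delta_{ij}[\mu_i]$ on $M_\mu$. Then these operators define
an action of $\dot U_\QQ$.
\end{lem}
\begin{proof}
Let $\mathbf F$ be the free $\QQ$-algebra on letters $\theta_i$, with the
twisted coproduct $r$ of [L1, 1.2.2]. The kernel $J$ of
$\mathbf F\to U^-_\QQ$ is a graded ideal and coideal, which vanishes in
heights $0$ and $1$. By [L1, 31.1.3] and symmetry, it is enough to show
that each $S\in J$ of degree $\beta$ acts as zero through
$\theta_i\mapsto F_i$. We use induction on $|\beta|$.

Let $J_0$ be the ideal generated by the elements of $J$ of smaller height.
It is a coideal and acts as zero, so we may assume that $S\notin J_0$.
In the braided Hopf algebra $\mathbf F/J_0$ the element $S$ is primitive,
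hence fixed by the square of the antipode. The antipode reverses a word
of degree $\beta$ and multiplies it by
$(-1)^{|\beta|}v^{(\beta,\beta)/2-|\beta|}$. Therefore
$(\beta,\beta)=2|\beta|>0$, and $c=(\beta,\al_i)>0$ for some $i$.

By [L1, 3.1.6], $E_iS-SE_i$ is expressed through the coefficients of
$\theta_i\otimes{}$ and ${}\otimes\theta_i$ in $r(S)$. These lie in $J_0$,
so $S$ commutes with $E_i$. Now $M$ is a sum of finite dimensional simple
modules for $E_i,F_i$. Let $x$ be a lowest vector of one of them, of
$i$-weight $-n$. Then $E_i^{n+1}Sx=0$. Since $E_i^{n+c}$ is injective in
$i$-weight $-n-c$, we get $Sx=0$. Hence $S$ acts as zero.
\end{proof}

\para{1.4.}
Assume that $\Gamma$ is of finite type, and let $\Pi$ be the set of
dominant weights $\mu\le\la$. Let $\CS_R(\la)$ be the image of $\dot U_R$
in $\bigoplus_{\mu\in\Pi}\End_R\vD_R(\mu)$. This is the specialization to
$R$ of the generalized $q$-Schur algebra of [D]. Indeed, the latter is a
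quotient of $\dot U_R$ acting on these modules and is free of rank
$\sum_{\mu\in\Pi}(\operatorname{rank}\vD_R(\mu))^2$, so it acts faithfully
by Lemma 1.2. For type $A_{m-1}$ and $\la=n\varpi_1$, it is the $v$-Schur
algebra $\CS_v(m,n)$.

\section{Quiver varieties twisted by Frobenius}
\para{2.1.}
Let $k=\ol\FF_p$. For a vector bundle $V$ on a $k$-scheme, let $V'$ be its
pull-back by the absolute Frobenius $\xi\mapsto\xi^v$, and similarly for
maps. For a matrix $f$, the matrix $f'$ is obtained by raising each entry
to the $v$-th power. Over an algebraically closed field, we also regard a
linear map $V'\to U$ as a semilinear map $V\to U$.

Let $\Omega$ be the set of oriented edges $h:o(h)\to t(h)$, and let
$\bar h$ be the reverse of $h$. Fix signs $\omega(h)=-\omega(\bar h)$.
Fix a dominant weight $\la$ and put $W_i=k^{\la_i}$. A \emph{datum} $y$ of
dimension $\nu$ consists of vector bundles $V_i$ of rank $\nu_i$ and maps
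\[
x_h:V_{o(h)}'\to V_{t(h)},\qquad a_i:V_i'\to W_i,\qquad b_i:W_i'\to V_i
\]
satisfying the following relation. Put
$\wt V_i=W_i\oplus\bigoplus_{o(h)=i}V_{t(h)}$. Let $A_i:V_i'\to\wt V_i$
have components $a_i,x_h$, and let $B_i:\wt V_i'\to V_i$ have components
$b_i,\omega(h)x_{\bar h}$. Then
\begin{equation*}\tag{2.1.1}
B_iA_i'=0\qquad(i\in I).
\end{equation*}
The rank of $\wt V_i$ is $\mu_i+2\nu_i$, where $\mu=\la-\nu$.

The datum is \emph{stable} if, at each geometric point, $\ker a$ contains
no non-zero graded subspace stable under the $x_h$. In that case $A_i$ is
injective, and we regard $V_i'$ as a subbundle of $\wt V_i$. Let $Y$ be
the scheme of stable data on the spaces $k^{\nu_i}$. The group
$G=\prod GL_{\nu_i}$ acts on it by change of basis, so that
$x_h\mapsto g_{t(h)}x_h(g_{o(h)}')^{-1}$. The stack of stable data is
\[
\FM(\nu)=[Y/G].
\]
The stabilizers have only one point, but they are not reduced. We keep
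the stack because it is smooth.

\begin{prop}
{\rm(i)} $\FM(\nu)$ is empty, or smooth of pure dimension $2d(\nu)$.

{\rm(ii)} $\FM(\nu)$ is separated, and there is a finite universal
homeomorphism from a quasi-projective scheme onto $\FM(\nu)$.
\end{prop}
\begin{proof}
We begin with (ii). For a path $\gamma$ of length $|\gamma|\ge0$, let
$x_\gamma$ be the composite of the semilinear maps along $\gamma$, and put
$c_\gamma=a\circ x_\gamma$. The subspaces
\begin{equation*}\tag{2.2.1}
V^{[m]}=\bigcap_{|\gamma|<m}\ker c_\gamma
\end{equation*}
decrease strictly until they become constant. So stability means that
$V^{[s]}=0$, where $s=|\nu|$. For each path $\gamma$ from $i$ with
$|\gamma|<s$, raise the entries of the matrix of $c_\gamma$ to the power
$v^{s-1-|\gamma|}$, and collect all the rows in one matrix $C_i(y)$.
Stability means that each $C_i(y)$ has rank $\nu_i$. It is therefore an
open condition, and $y\mapsto(C_i(y))$ is an affine morphism from $Y$ to a
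product $\mathit{St}$ of varieties of injective matrices.

This morphism is equivariant if $G$ acts on $\mathit{St}$ through the
$v^s$-th power Frobenius of $G$. That action is proper, so $\FM(\nu)$ is
separated. Let $\wh Y$ be the pull-back of $Y$ by the $v^s$-th power map
$\mathit{St}\to\mathit{St}$. Then $\wh Y\to\mathit{St}$ is affine and
equivariant for the ordinary action. Hence $\wh Y/G$ is a scheme, affine
over a product of Grassmannians, and $\wh Y/G\to\FM(\nu)$ is the required
morphism.

We show (i). The entries of $A_i'$ have differential zero, so the
differential of (2.1.1) is $dB_i\cdot A_i'$. The entries of the various
$B_i$ are, up to sign, distinct coordinates, and $A_i'$ is injective.
Thus the equations have independent differentials. The dimension of
$[Y/G]$ is
$\sum_h\nu_{o(h)}\nu_{t(h)}+2\sum\la_i\nu_i-2\sum\nu_i^2=2d(\nu)$.
\end{proof}

\para{2.3.}
For a quotient stack $\CX$, let $A(\CX)=\bigoplus A_n(\CX)$ be its Chow
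group [EG] tensored with $R$. We use Chern classes, flat pull-backs and
refined Gysin maps as in [F], [EG]. The Chern roots of $V'$ are $v$ times
those of $V$.

We need push-forwards by some non-representable morphisms. Call a
separated quotient stack $\CX$ \emph{thin} if there is a finite universal
homeomorphism $g$ from a scheme onto $\CX$. Thin stacks are closed under
substacks, Grassmann and vector bundles, and fibre products. Thus all the
stacks below are thin.

A finite universal homeomorphism of schemes induces an isomorphism on
Chow groups tensored with $R$, since it is bijective on subvarieties and
purely inseparable on their function fields. Applying this to the
approximating spaces of [EG], we see that $g_*$ is bijective. For a proper
morphism $f$ of thin stacks with source $\CX$, the morphism $fg$ is
representable, and we put
\[
f_*=(fg)_*\,g_*^{-1}.
\]
Two choices of $g$ are dominated by their fibre product. It follows that
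$f_*$ is well defined and functorial. The projection formula, and the
compatibility with refined Gysin maps and open restrictions, are inherited
from the representable case. We also have the following properties.

\medskip\noindent
(2.3.1) If $\CX$ has pure dimension $n$, then $A_n(\CX)$ is free on the
classes of its reduced irreducible components.

\medskip\noindent
(2.3.2) If $f$ is proper and injective on geometric points, it sends the
class of an integral closed substack to a power of $p$ times the class of
its image.

\medskip\noindent
(2.3.3) If $f:\CX\to\mathcal Y$ is a gerbe whose automorphism groups are
infinitesimal of order $m$, then $f_*[\CX]=m^{-1}[\mathcal Y]$. Indeed, a
local section of $f$ is finite and flat of degree $m$.

\para{2.4.}
Let $C\to\CX$ and $D\to\CX$ be morphisms of thin stacks, with $\CX$
smooth. For $\xi\in A(C)$ and $\zeta\in A(D)$, let
$\xi\cdot\zeta\in A(C\times_\CX D)$ be the Gysin pull-back of
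$\xi\times\zeta$ along the diagonal of $\CX$. This product is associative
and commutes with proper push-forward. We use three standard cases
[F, Ch.~6, 8, 14], in each of which $C$ is smooth.
\begin{enumerate}
\item[(a)] If $D$ is smooth, and $C\times_\CX D$ is smooth of the expected
dimension $\dim C+\dim D-\dim\CX$, then $[C]\cdot[D]=[C\times_\CX D]$.
\item[(b)] If $C\to\CX$ is flat, then $[C]\cdot\zeta$ is the flat
pull-back of $\zeta$.
\item[(c)] If $C$ is the zero locus of a regular section on a Grassmann
bundle over $\CX$, then $[C]\cdot\zeta$ is obtained by pulling $\zeta$
back to that bundle and applying the localized Euler class of the section.
\end{enumerate}

\para{2.5.}
For $\ka\le\nu$, let $P(\ka,\nu)$ be the stack of pairs $(y,V^0)$, where
$y\in\FM(\nu)$ and $V_i^0\subset V_i$ is a subbundle of rank $\ka_i$
containing the image of $B_i$, for each $i$. Then $V^0$ carries a stable
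datum $y^0$, and we have morphisms
\[
\FM(\ka)\xleftarrow{\ \pi_-\ }P(\ka,\nu)\xrightarrow{\ \pi_+\ }\FM(\nu).
\]
For a geometric point $y$ of $\FM(\nu)$, put
$\ve_i(y)=\dim\operatorname{coker}B_i$ and $T_i=\ker B_i/V_i''$. The
function $\ve_i$ is upper semicontinuous, and for $\mu=\la-\nu$ we have
\begin{equation*}\tag{2.5.1}
\dim T_i=\mu_i+\ve_i(y).
\end{equation*}

\begin{lem}
{\rm(i)} Put $\mu=\la-\nu$ and $n_i=\nu_i-\ka_i$. Then $P(\ka,\nu)$ is
smooth of dimension $2d(\nu)-\sum n_i(\mu_i+n_i)$. It is the zero locus of
a regular section of $\bigoplus_i\Hom(\wt V_i'/V_i'',V_i/V_i^0)$ on a
product of Grassmann bundles over $\FM(\nu)$.

{\rm(ii)} Let $\nu=\ka+n\al_i$. Then $\dim P(\ka,\nu)=d(\ka)+d(\nu)$.
On the bundle $\Gr_n(\wt V_i/(V_i^0)')$ over $\FM(\ka)$, with tautological
subbundle $N$, the map $B_i$ induces a regular section of
$\Hom(N',V_i^0)$. Let $\ol P$ be its zero locus. Then $\pi_-$ factors
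through a gerbe $P(\ka,\nu)\to\ol P$ with infinitesimal groups of order
$v^{n\nu_i}$, and $N$ pulls back to $(V_i/V_i^0)'$. In particular,
$\pi_+$ and $\pi_-$ are proper.

{\rm(iii)} In {\rm(ii)}, the fibre of $\pi_-$ at $y^0$ is homeomorphic to
$\Gr_n(T_i)$. Let $P^\circ$ be the open part where $\ve_i(y^0)=0$. On
$P^\circ$, the map $\pi_-$ is a composite of the above gerbe, a finite
flat universal homeomorphism of $p$-power degree, and a Grassmann bundle.
Moreover $P^\circ=\pi_+^{-1}\{\ve_i\le n\}$, and $\pi_+$ maps it
bijectively onto $\{\ve_i=n\}$.
\end{lem}
\begin{proof}
(i) The section is induced by the $B_i$. Its zero locus is the quotient,
by a parabolic subgroup of $G$, of the subscheme of $Y$ where each $B_i$
takes values in $k^{\ka_i}$. The proof of Proposition 2.2 (i) shows that
this subscheme is smooth. Compared with $Y$, it has
$\sum n_i(\mu_i+2\nu_i)$ fewer variables and $\sum n_i\nu_i$ fewer
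equations. So its codimension is the rank of the bundle, and (i) follows.

(ii) The dimension is given by (i) and (1.1.1). Let $y^0$ be given over
some base. An extension $y$ is determined by a bundle $V_i\supset V_i^0$
and an extension of $A_i$ to $V_i'$ with $B_iA_i'=0$; the relations at the
other vertices do not change. A subspace violating stability meets $V^0$
trivially, so it is concentrated at $i$ and is killed by $A_i$. Hence $y$
is stable if and only if $A_i$ is injective.

Thus $y$ amounts to a point $N$ of $\ol P$, together with a bundle
$V_i\supset V_i^0$ and an identification of $V_i'$ with the preimage of
$N$ in $\wt V_i$ which is the identity on $(V_i^0)'$. Such a choice exists
locally, and two choices become isomorphic after extracting $v$-th roots.
Its automorphism group is the kernel of $g\mapsto g'$ on the group of
automorphisms of $V_i$ fixing $V_i^0$ pointwise. The latter group is
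smooth of dimension $n\nu_i$, so we have a gerbe as stated. Finally,
$\ol P$ has the expected codimension $n\ka_i$ by (1.1.1).

(iii) The condition defining $\ol P$ is $N'\subset T_i$. Where $\ve_i=0$,
the spaces $T_i$ form a vector bundle, and $\ol P$ is the preimage of
$\Gr_n(T_i)$ under the relative Frobenius $N\mapsto N'$ of the Grassmann
bundle. For the last assertion, note that $\ve_i(y)=\ve_i(y^0)+n$, and
that $V_i^0$ is the image of $B_i$ if $\ve_i(y)=n$.
\end{proof}

\para{2.7.}
We define $Z$ on geometric points. Let $\wh W_i$ be the product, over all
paths $\gamma$ from $i$, of the space $W_j$ at the end $j$ of $\gamma$.
A scalar $\xi$ acts on the factor $\gamma$ by $\xi^{v^{|\gamma|+1}}$.
Shifting paths defines semilinear operators $x_h$ on
$\wh W=\bigoplus\wh W_i$. For a stable datum, $u\mapsto(c_\gamma u)$
embeds $V$ in $\wh W$ compatibly with the $x_h$, and $a$ becomes the
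projection to the paths of length $0$.

Thus a point of $\FM(\nu)$ is an $x$-stable graded subspace
$V\subset\wh W$ with a map $b:W\to V$, such that (2.1.1) holds on $V$.
If two points have the same $b$, then $V^1\cap V^2$ and $V^1+V^2$ are
again points. We write $y^1\sim y^2$ if $b^1=b^2$ and
\[
x_\gamma V^1\subset V^2,\qquad x_\gamma V^2\subset V^1
\]
for all sufficiently long paths $\gamma$. This is an equivalence relation.
Put
\[
Z(\nu,\ka)=\{(y^1,y^2)\in\FM(\nu)\times\FM(\ka)\mid y^1\sim y^2\},
\qquad L(\nu)=Z(\nu,0).
\]
So $L(\nu)\subset\FM(\nu)$ is the locus where $b=0$ and $x$ is nilpotent.

\begin{prop}
$Z(\nu,\ka)$ is closed, is proper over each factor, and has pure dimension
$d(\nu)+d(\ka)$ if it is not empty.
\end{prop}
\begin{proof}
We have $y^1\sim y^2$ if and only if one can go down from $V^1$ and then
up to $V^2$ by steps which are points of stacks $P(\beta,\beta+\al_i)$.
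Indeed, take composition series of the nilpotent modules
$V^1/(V^1\cap V^2)$ and $V^2/(V^1\cap V^2)$. There are finitely many types
of such chains. The chains of one type form a stack which is proper over
either end, by Lemma 2.6. Since the $\FM$ are separated, the first two
assertions follow.

For the dimension we use induction on $|\nu|+|\ka|$. Let $C$ be an
irreducible component. Suppose that the generic value of $\ve_i(y^1)$ on
$C$ is $n>0$. By Lemma 2.6 (iii), the part of $Z(\nu,\ka)$ where
$\ve_i(y^1)=n$ is homeomorphic to a Grassmann bundle over the open part of
$Z(\nu-n\al_i,\ka)$ where $\ve_i(y^1)=0$. The fibres have dimension
$d(\nu)-d(\nu-n\al_i)$. Hence $C$ corresponds to a component $C^\flat$ of
$Z(\nu-n\al_i,\ka)$, and has the required dimension. The same applies to
$y^2$.

In the remaining case, all $\ve_i$ vanish at both members of a general
pair in $C$. Then $V^1=\sum_hx_hV^1+b(W)$. Iterating this equality gives
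$V^1\subset V^2$, and similarly $V^2\subset V^1$. So $\nu=\ka$ and $C$ is
a component of the diagonal.
\end{proof}

\section{The Weyl module as a group of cycles}
\para{3.1.}
We give $Z(\nu,\ka)$ the reduced structure, and put
\[
\CH=\bigoplus_{\nu,\ka}A_{d(\nu)+d(\ka)}(Z(\nu,\ka)),\qquad
\CL=\bigoplus_\nu A_{d(\nu)}(L(\nu)).
\]
These are free $R$-modules on the irreducible components. The product of
2.4 over the middle factor, followed by push-forward, makes $\CH$ an
associative algebra. The images $\delta_\nu$ of $[\FM(\nu)]$ under the
diagonal maps are orthogonal idempotents, and $\CL=\CH\delta_0$. In the
same way, $\CH$ acts on $\bigoplus_\nu A(\FM(\nu))$.

Exchanging the two factors gives an anti-automorphism $x\mapsto x^t$ of
$\CH$. For cycles $x,y\in A_{d(\nu)}(L(\nu))$, their intersection number
in $\FM(\nu)$ is
\[
\langle x,y\rangle=x^ty\in\delta_0\CH\delta_0=R.
\]

Let $f_i^{[n]}$ be the formal sum over $\ka$ of the images of
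$[P(\ka,\ka+n\al_i)]$ in $A(Z(\ka+n\al_i,\ka))$, and let $e_i^{[n]}$ be
its transpose. We omit $[n]$ if $n=1$. Let $n_{ij}$ be the number of
$h:i\to j$ with $\omega(h)=1$, and put
\[
\sigma_i^+(\nu)=(-1)^{1+\la_i+\sum_jn_{ij}\nu_j},\qquad
\sigma_i^-(\nu)=(-1)^{\sum_jn_{ji}\nu_j}.
\]
We can now state the main theorem.

\begin{thm}
Let $\Gamma$ be a finite graph without loops, and $\la$ a dominant weight.

{\rm(i)} There is an $R$-algebra homomorphism $\Phi:\dot U_R\to\CH$ with
\[
1_{\la-\nu}\mapsto\delta_\nu,\quad
E_i1_{\la-\nu}\mapsto v\sigma_i^+(\nu)e_i\delta_\nu,\quad
F_i1_{\la-\nu}\mapsto\sigma_i^-(\nu)f_i\delta_\nu
\]
for $\nu\in\NN[I]$, which kills all other $1_\mu$.

{\rm(ii)} There is an isomorphism of $\dot U_R$-modules
$\vD_R(\la)\simeq\CL$ sending $\eta$ to $\delta_0$.

{\rm(iii)} On the weight space $\la-\nu$, we have
$(x,y)=(-1)^{d(\nu)}v^{|\nu|}\langle x,y\rangle$.

{\rm(iv)} If $\Gamma$ is of finite type, then $\Phi$ induces an
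isomorphism $\CS_R(\la)\simeq\CH$.
\end{thm}

Since $v$ is a unit in $R$, parts (ii) and (iii) give the following.

\begin{cor}
Let $M_\nu$ be the intersection matrix of the irreducible components of
$L(\nu)$, and let $\ell\ne p$ be a prime. Then
$\dim L_{\FF_\ell}(\la)_{\la-\nu}$ is the rank of $M_\nu$ modulo $\ell$.
More generally, the multiplicity of the weight $\la-\nu$ in the $j$-th
Jantzen layer of $\vD_{\FF_\ell}(\la)$ is the number of elementary
divisors of $M_\nu$ of $\ell$-adic valuation $j$.
\end{cor}

By Dirichlet's theorem, every parameter in $\FF_\ell^\times$ is the
residue of some prime $v$. Complex roots of unity $\zeta$ are also
covered, one weight space at a time. Indeed, the rank of a matrix over
$\ZZ[\zeta]$ is preserved modulo almost all primes, and infinitely many of
these have a prime residue field.

The theorem rests on the following relations.

\begin{prop}
Put $\mu=\la-\nu$. Then we have
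\begin{enumerate}
\item[(i)] $f_if_i^{[n-1]}=(-v)^{n-1}[n]f_i^{[n]}$ for $n\ge2$,
\item[(ii)] $e_if_j=f_je_i$ for $i\ne j$,
\item[(iii)] $(e_if_i-f_ie_i)\delta_\nu=(-1)^{\mu_i-1}v^{-1}[\mu_i]\delta_\nu$.
\end{enumerate}
\end{prop}

\para{3.5.}
The proof of Proposition 3.4 is given in Section 4. We grant it for now,
and prove Theorem 3.2 (i). The signs $\sigma_i^\pm(\nu)$ do not depend on
$\nu_i$, and their product is $(-1)^{\mu_i-1}$. Changing $\nu_j$ by one in
$\sigma_i^+$, or $\nu_i$ by one in $\sigma_j^-$, gives the same factor
$(-1)^{n_{ij}}$. Hence the proposed images of $E_i,F_j$ satisfy the
commutation relation of Lemma 1.3.

They act locally nilpotently on $\QQ\otimes\CH$ by left multiplication,
since the injectivity of $A_i$ forces $\FM(\nu+n\al_i)=\emptyset$ for
large $n$. By Lemma 1.3 we obtain an action of $\dot U_\QQ$ commuting with
right multiplication, hence a homomorphism
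$\Phi:\dot U_\QQ\to\QQ\otimes\CH$. By Proposition 3.4 (i) and its
transpose, the images of $F_i^{(n)}1_{\la-\nu}$ and $E_i^{(n)}1_{\la-\nu}$
are $f_i^{[n]}\delta_\nu$ and $e_i^{[n]}\delta_\nu$, up to units of $R$.
So $\Phi(\dot U_R)\subset\CH$, and (i) follows.

\begin{lem}
As a $\dot U_R$-bimodule, $\CH$ is generated by the components of the
diagonals. Moreover, $\CL=U_R^-\delta_0$.
\end{lem}
\begin{proof}
We use induction on $|\nu|+|\ka|$. Let $C$ be a component of $Z(\nu,\ka)$
on which $\ve_i(y^1)$ has generic value $n>0$, and let $C^\flat$ be as in
the proof of Proposition 2.8. The cycle $f_i^{[n]}[C^\flat]$ is supported
where $\ve_i(y^1)\ge n$. On the open set where $\ve_i(y^1)\le n$, it is
obtained from $[C^\flat]$ by flat pull-back along $P^\circ$ and an
injective proper push-forward. By Lemma 2.6 (iii), 2.4 (b) and (2.3.2),
it equals a power of $p$ times $[C]$ there. Thus
\[
f_i^{[n]}[C^\flat]=p^c[C]+\sum_Dr_D[D]\qquad(c\in\ZZ,\ r_D\in R),
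\]
where $\ve_i(y^1)>n$ on each $D$. By descending induction on $n\le\nu_i$,
the class $[C]$ lies in the $U_R^-$-span of components with smaller $\nu$.
The same argument applies to $y^2$, with right multiplication by
$e_i^{[n]}$. The remaining components lie on a diagonal. If $\ka=0$, only
$y^1$ is involved, and the only diagonal is $Z(0,0)$.
\end{proof}

\para{3.7.}
We prove (ii) and (iii) of Theorem 3.2. The element $\delta_0\in\CL$ is
killed by $E_i^{(n)}$ for $n>0$ and by $F_i^{(n)}$ for $n>\la_i$. By
(1.1.2) and Lemma 3.6, we have a surjection $\vD_R(\la)\to\CL$. Both sides
are non-zero free $R$-modules, so it is bijective by Lemma 1.2.

If $x$ has weight $\mu=\la-\nu$ and $y$ has weight $\mu-\al_i$, then
$f_i^t=e_i$ gives
\[
\langle F_ix,y\rangle=(-1)^{\mu_i-1}v^{-1}\langle x,E_iy\rangle .
\]
Since $\mu_i-1=d(\nu+\al_i)-d(\nu)$, the right hand side of (iii) is a
contravariant form. Its value on $\delta_0$ is $1$, and (iii) follows.

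For (iv) we need a connectedness result.

\begin{lem}
{\rm(i)} Every connected component of $\FM(\nu)$ meets $L(\nu)$. Hence
$\FM(\nu)\ne\emptyset$ if and only if $\mu=\la-\nu$ is a weight of
$\vD_R(\la)$.

{\rm(ii)} The locus $\ve_i=\max(0,-\mu_i)$ is open and dense in
$\FM(\nu)$.

{\rm(iii)} If $\Gamma$ is of finite type, $\FM(\nu)$ is empty or
connected.
\end{lem}
\begin{proof}
(i) Let $y\in Y$. Split the filtration (2.2.1) as $V=\bigoplus V^{(m)}$,
and choose adapted bases. Then $a$ vanishes on $V^{(m)}$ for $m>0$, and
$x$ has a block $V^{(m)}\to V^{(j)}$ only if $j\ge m-1$. Put $r_0=0$ and
$r_m=v^{-1}+\cdots+v^{-m}$. Transform the stable datum $(tx,a,t^{1+v}b)$
by the element of $G$ acting as $t^{r_m}$ on $V^{(m)}$. Here $t$ is taken
to be a large $v$-power of a parameter, so that all exponents are
integers.

The block $V^{(m)}\to V^{(j)}$ is multiplied by $t^{1+r_j-vr_m}$. Since
$vr_m=1+r_{m-1}$ for $m\ge1$, the exponent is zero if $j=m-1$ and positive
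otherwise. The map $a$ is unchanged, and $b$ tends to $0$ with $t$. So the
family extends to $t=0$, where $x$ is nilpotent. The limit is stable,
because it is graded and the maps $c_\gamma$ with $|\gamma|=m$ are
unchanged on $V^{(m)}$. The second assertion follows from
Theorem 3.2 (ii).

(ii) We have $\ve_i\ge\max(0,-\mu_i)$ by (2.5.1). By Lemma 2.6, the locus
$\ve_i=n$ is empty or has codimension $n(\mu_i+n)$. This proves (ii).

(iii) We use induction on $|\nu|$, and assume that $\nu\ne0$. If
$\mu_i=-n<0$ for some $i$, the dense locus $\ve_i=n$ is homeomorphic to an
open part of $\FM(\nu-n\al_i)$. The latter is irreducible by smoothness
and induction, and we are done.

Assume that $\mu$ is dominant, and let $J$ be the support of $\nu$. For
$i\in J$, let $\FM_i\subset\FM(\nu)$ be the image of $P(\nu-\al_i,\nu)$.
These sets cover $L(\nu)$, so by (i) it is enough to show that their union
is connected. By (2.5.1), the fibres of $P(\nu-\al_i,\nu)$ over
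$\FM(\nu-\al_i)$ are homeomorphic to non-empty projective spaces. Hence
each $\FM_i$ is empty or connected.

Suppose that $i\ne j$ and that $\mu+\al_i+\al_j$ is a weight. Its values
on $\al_i^\vee$ and $\al_j^\vee$ are positive. So a point of
$\FM(\nu-\al_i-\al_j)$ can be enlarged at $i$ and at $j$, and the sum of
the two enlargements lies in $\FM_i\cap\FM_j$. It remains to show that
$\mu+\al_i+\al_j$ is a weight whenever $i,j\in J$ are adjacent, or lie in
different connected components of $J$.

More generally, let $\chi=\mu+\beta\le\la$, where $\beta$ is a sum of
positive roots supported on distinct components of $J$. We show by
descending induction on $|\beta|$ that $\chi$ is a weight. This is clear
if $\chi$ is dominant. Otherwise $\chi_r<0$ for some $r$. Since $\la$ is
dominant, $\al_r$ occurs in $\la-\chi$; in particular $r\in J$. Only the
summand $\beta_0$ of $\beta$ on the component of $r$ can pair
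non-trivially with $\al_r$. Thus $\chi_r=(\beta_0,\al_r)=-1$, and
$\beta_0+\al_r$ is a root. The reflected weight $\chi+\al_r$ is of the
same form as $\chi$, and the induction applies.
\end{proof}

\para{3.9.}
We prove Theorem 3.2 (iv). By Lemma 3.8, each non-empty diagonal is
irreducible, and its class is $\delta_\nu$ up to a unit. So $\Phi$ is
surjective by Lemma 3.6. Also $\CH$ has finite rank by Lemma 3.8 (i).
Finite dimensional $\dot U_\QQ$-modules are semisimple [J, Ch.~5, 6].
Hence
\[
\QQ\otimes\CH\simeq\bigoplus_{\mu\in\Pi_1}\End\vD_\QQ(\mu)
\]
for a set $\Pi_1$ of dominant weights, and $\Pi_1\subset\Pi$ by (i).

Let $\mu=\la-\nu\in\Pi$. If $\mu\notin\Pi_1$, the weight space $\mu$ of
every $\QQ\otimes\CH$-module is spanned by the images of the $F_i$. Then
$\delta_\nu\in\sum_if_i(\QQ\otimes\CH)$, so $\delta_\nu$ is supported
where some $\ve_i(y^1)>0$. But by Lemma 3.8, $\FM(\nu)$ is non-empty and
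all $\ve_i$ vanish on a dense open part. This contradiction shows that
$\Pi_1=\Pi$. Since $\CH$ is torsion free, it is the image of $\dot U_R$ in
the above sum, namely $\CS_R(\la)$. This completes the proof of
Theorem 3.2, granting Proposition 3.4.

\para{3.10.}
We return to an arbitrary $\Gamma$, and let $\la$ vary. Let $\vL(\nu)$ be
the variety of nilpotent semilinear tuples $(x_h)$ on the spaces
$k^{\nu_i}$ such that $\sum_{o(h)=i}\omega(h)x_{\bar h}x_h'=0$ for all
$i$. This is the twisted form of Lusztig's nilpotent variety. The stack
$L(\nu)$ is the quotient by $G$ of an open subset of
$\vL(\nu)\times\bigoplus\Hom(V_i',W_i)$. For an irreducible component $C$
of $\vL(\nu)$, let $C_\la$ be the part of $L(\nu)$ lying over $C$. The
non-empty $C_\la$ are exactly the components of $L(\nu)$. The following is
a quantum analogue of the main result of [L3].

\begin{thm}
There is a unique basis $\{u_C\}$ of $U_R^-$, indexed by the irreducible
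components of the varieties $\vL(\nu)$, such that $u_C\eta=[C_\la]$ in
$\vD_R(\la)$ for every dominant $\la$. In particular, the non-zero vectors
$u_C\eta$ form a basis of $\vD_R(\la)$.
\end{thm}
\begin{proof}
Let $\la^+=\la+\la^*$ with $\la^*$ dominant, and write $W^+=W\oplus W^*$.
We mark the objects for $\la^+$ by $+$. Let $\CK(\nu)\subset\FM^+(\nu)$ be
the zero locus of the component $a^*$ of $a$ in $W^*$. It is a vector
bundle over $\FM(\nu)$, with fibre coordinate $b^*$. So it is smooth of
dimension $d(\nu)+d^+(\nu)$, and $a^*$ is a regular section. Since
$\CK(\nu)\cap L^+(\nu)=L(\nu)$, the product with $[\CK(\nu)]$ defines a
map $\varphi:\CL^+\to\CL$. A neighbourhood of $L(\nu)$ in $L^+(\nu)$ is
the vector bundle over $L(\nu)$ with fibre coordinate $a^*$. Hence
$\varphi[C_{\la^+}]=[C_\la]$.

The two fibre products
\[
\CK(\nu+\al_i)\times_{\FM^+(\nu+\al_i)}P^+(\nu,\nu+\al_i),\qquad
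P(\nu,\nu+\al_i)\times_{\FM(\nu)}\CK(\nu)
\]
are the same vector bundle over $P(\nu,\nu+\al_i)$, whose fibre consists
of the maps $b^*$ with values in $V^0$. It has the expected dimension in
both cases. By 2.4 (a), $\varphi$ commutes with $f_i$. The signs
$\sigma_i^-$ do not depend on $\la$, so $\varphi(u\eta^+)=u\eta$ for all
$u\in U_R^-$.

If $\la_i\ge\nu_i$ for all $i$, then all $C_\la$ are non-empty, and
$u\mapsto u\eta$ is bijective in degree $\nu$ by (1.1.2). Define $u_C$ by
$u_C\eta=[C_\la]$ for one such $\la$. The same equality holds for
$\la+\la^*$, since $\varphi$ is then bijective in degree $\nu$. Exchanging
the roles of $\la$ and $\la^*$, we obtain it for the arbitrary weight
$\la^*$.
\end{proof}

\rem{3.12.}
Let $\Gamma$ be of type $A_{m-1}$ and $\la=n\varpi_1$. As in [N1, \S7],
stability makes the maps $V_j\to\cdots\to V_1\to k^n$ injective. A point
of $\FM(\nu)$ is then a flag $k^n=F_0\supset\cdots\supset F_m=0$, together
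with a map $\theta=a\circ b$ such that
\[
\theta(\xi u)=\xi^{v^2}\theta(u),\qquad\theta F_j\subset F_{j+1}.
\]
Two points are equivalent when they have the same $\theta$. Theorem 3.2
realizes $\CS_v(m,n)$ on the components of this twisted Steinberg variety.
For complete flags, it realizes the Hecke algebra of $\mathfrak S_n$ with
$(T_i-v)(T_i+v^{-1})=0$.

For a disjoint union of $l$ such graphs, the spaces are products, and
$\CH$ is a tensor product of $v$-Schur algebras. These tensor products are
the summands of the algebra $\ol\CS^{\mathbf p}$ for
$\mathbf p=(1,\dots,1)$ in [SW, Th.~1.15], from which Shoji and Wada
derive their product formula.

\rem{3.13.}
If $\Gamma$ is of type $A_{n-1}^{(1)}$ and
$\la=\Lambda_{s_1}+\cdots+\Lambda_{s_l}$, Theorem 3.2 realizes at $q=v$
the submodule of the Fock space $\mathbf F_q[\mathbf s]$ generated by the
vacuum. We have not constructed in this way the whole Fock space, nor the
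whole cyclotomic $v$-Schur algebra for $l>1$. We also do not know how the
basis $\{u_C\}$ depends on $v$.

\section{Composition of Hecke correspondences}
\para{4.1.}
This section proves Proposition 3.4, using only Section 2 and the
definitions in 3.1. We begin with (i). Put $\nu^1=\ka+(n-1)\al_i$ and
$\nu^2=\ka+n\al_i$. The fibre product $\mathcal T$ of $P(\nu^1,\nu^2)$ and
$P(\ka,\nu^1)$ classifies chains $V^0\subset V^1\subset V^2$ such that
$V_i^0$ contains the image of $B_i$. It is a $\mathbb P^{n-1}$-bundle over
$P(\ka,\nu^2)$, so its dimension exceeds the expected one by $n-1$. Put
$D=V_i^1/V_i^0$ and $Q=V_i^2/V_i^1$.

By Lemma 2.6 (i), $P(\ka,\nu^1)$ is cut out by a section of
$\Hom(\wt V_i'/(V_i^1)'',D)$. After pull-back to $P(\nu^1,\nu^2)$, this
section lies in the subbundle $\Hom(\wt V_i'/(V_i^2)'',D)$, by (2.1.1).
The subbundle has corank $n-1$, so the section is regular in it. By
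2.4 (c), the product of the two classes is
\[
c_{n-1}(\Hom(Q'',D))\cap[\mathcal T].
\]
On a fibre $\mathbb P^{n-1}$, the class $z=c_1(Q)$ is the hyperplane
class, $c_1(Q'')=v^2z$, and $c_j(D)=(-z)^j$. Thus the above class has
degree
\[
\sum_{j=0}^{n-1}(-1)^j(-v^2)^{n-1-j}=(-v)^{n-1}[n]
\]
on each fibre. Pushing forward to $P(\ka,\nu^2)$ proves (i).

\begin{lem}
For any $i,j\in I$, the cycles $e_if_j\delta_\nu$ and $f_je_i\delta_\nu$
agree on the open set where $y^1\ne y^2$.
\end{lem}
\begin{proof}
The first cycle is computed on the stack of diagrams
$V^1\subset V\supset V^2$, and the second on the stack of diagrams
$V^1\supset V^0\subset V^2$. Here $V^2$ has dimension $\nu$ and $V$ has
dimension $\beta=\nu+\al_j$. We restrict both stacks to the given open
set.

In the first stack, $V\to V/V^1\oplus V/V^2$ is then surjective, and its
kernel $V^0$ gives a diagram of the second kind. Conversely, a diagram of
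the second kind has a push-out $V=V^1\oplus_{V^0}V^2$, which carries a
datum. At a geometric point, $V^1$ and $V^2$ are distinct subspaces of
$\wh W$ containing $V^0$ with codimension one. So $V$ embeds in $\wh W$
and is stable. These constructions work over any base and are mutually
inverse. Hence the two open stacks are isomorphic, compatibly with the
maps to $(y^1,y^2)$.

If $i\ne j$, the first stack is $P(\beta-\al_i-\al_j,\beta)$. If $i=j$, it
is open in a $\mathbb P^1\times\mathbb P^1$-bundle over
$P(\beta-2\al_i,\beta)$. By Lemma 2.6 (i) and (1.1.1), it is in both cases
smooth of dimension $d(\beta-\al_i)+d(\beta-\al_j)$. This is the expected
dimension for both products, and the lemma follows from 2.4 (a).
\end{proof}

\para{4.3.}
If $i\ne j$, then $y^1$ and $y^2$ have different dimension vectors. So
Lemma 4.2 proves Proposition 3.4 (ii). If $i=j$, the lemma shows that
$(e_if_i-f_ie_i)\delta_\nu$ is the diagonal image of $c\,[\FM(\nu)]$, for
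a locally constant $R$-valued function $c$. We find $c$ by acting on the
unit of the Chow ring of $\FM(\nu)$:
\begin{equation*}\tag{4.3.1}
c=e_if_i(1)-f_ie_i(1),\qquad
f_i=\pi_{+*}\pi_-^*,\quad e_i=\pi_{-*}\pi_+^*.
\end{equation*}

For a bundle $U$ with Chern roots $u_j$, put $\chi_U(z)=\prod(z-u_j)$.
Let $\Res_z$ denote the coefficient of $z^{-1}$ in the expansion at
$z=\infty$. On $P(\ka,\ka+\al_i)$ we have the line bundle $Q=V_i/V_i^0$.
The bundles $\wt V_i$ for the two ends coincide there, since $\Gamma$ has
no loops.

\begin{lem}
For the projections of $P(\ka,\ka+\al_i)$ and for $r\ge0$, we have
\begin{align*}
\pi_{+*}\bigl(c_1(Q)^r\bigr)&=
\Res_z\frac{z^r\,\chi_{\wt V_i'}(z)}{\chi_{V_i''}(z)\,\chi_{V_i}(z)},
\tag{4.4.1}\\
\pi_{-*}\bigl(c_1(Q')^r\bigr)&=
\frac{(-1)^{\operatorname{rank}\wt V_i-1}}{v^{\ka_i+1}}\,
\Res_z\frac{z^r\,\chi_{V_i^0}(vz)\,\chi_{(V_i^0)'}(z)}{\chi_{\wt V_i}(z)}.
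\tag{4.4.2}
\end{align*}
\end{lem}
\begin{proof}
For the bundle of quotient lines of $U$, a polynomial $\psi$ in the first
Chern class of the tautological line pushes forward to
$\Res_z\psi(z)/\chi_U(z)$. For the bundle of lines in $U$, the same holds
with the sign $(-1)^{\operatorname{rank}U-1}$.

The Euler class of $\Hom(\wt V_i'/V_i'',Q)$ is the polynomial
$\chi_{\wt V_i'}(z)/\chi_{V_i''}(z)$ at $z=c_1(Q)$. So Lemma 2.6 (i) gives
(4.4.1). The Euler class of $\Hom(N',V_i^0)$ is
$(-1)^{\ka_i}\chi_{V_i^0}(vz)$ at $z=c_1(N)$. So Lemma 2.6 (ii) and
(2.3.3) give (4.4.2).
\end{proof}

\para{4.5.}
We now prove Proposition 3.4 (iii). Put $m=\mu_i$, so that $\wt V_i$ has
rank $m+2\nu_i$. By (1.1.1), the class $f_i(1)$ has codimension $m-1$, and
$e_i(1)$ has codimension $-m-1$. If $m=0$, both vanish and $c=0$, as
required.

In the other cases, note that $c$ has codimension zero. By the projection
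formula, we may therefore discard all classes of positive codimension
pulled back from $\FM(\nu)$. We write $\equiv$ for equality modulo these
classes.

Assume that $m>0$. Then $e_i(1)=0$. On $P(\nu,\nu+\al_i)$ put $u=c_1(Q)$.
By (4.4.1), we have
\[
\pi_+^*f_i(1)\equiv\Res_z\frac{z^m}{(z-v^2u)(z-u)}=[m]\,(vu)^{m-1}.
\]
Since $vu=c_1(Q')$, formula (4.4.2) gives
\[
c=e_if_i(1)=[m]\,\frac{(-1)^{m-1}}{v^{\nu_i+1}}
\Res_z\frac{z^{m-1}(vz)^{\nu_i}z^{\nu_i}}{z^{m+2\nu_i}}
=(-1)^{m-1}v^{-1}[m].
\]

Assume that $m<0$. Then $f_i(1)=0$ and $\nu_i>0$. On $P(\nu-\al_i,\nu)$
put $u=c_1(Q)$. Here $\chi_{V_i^0}(z)\equiv z^{\nu_i}/(z-u)$, and (4.4.2)
gives
\[
\pi_-^*e_i(1)\equiv(-1)^{m-1}\Res_z\frac{z^{-m}}{(vz-u)(z-vu)}
=(-1)^{m-1}v^{-1}[-m]\,u^{-m-1}.
\]
By (4.4.1), $\pi_{+*}(u^{-m-1})=1$. Hence
$c=-f_ie_i(1)=(-1)^{m-1}v^{-1}[m]$ again. This proves Proposition 3.4, and
with it Theorems 3.2 and 3.11.

\end{document}
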